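# Local Search with Load Prices for Capacitated Facility Location with Outliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Capacitated Facility Location with outliers and hard, non-uniform capacities. We give a deterministic polynomial-time $(2.375+\epsilon)$-approximation whenever the nonzero opening costs lie within a constant factor of each other. The best previous ratio was $3+\epsilon$ for identical opening costs (Friggstad and Wu, 2026). For unequal costs it was $60/11+\epsilon$ (Dabas, 2026), or $5+\epsilon$ without outliers (Bansal, Garg, and Gupta, 2012). For completely arbitrary opening costs we give a randomized $(3.2+\epsilon)$-approximation. Both algorithms respect the capacities and the outlier budget exactly.

The algorithms run local search on a potential that charges each facility for its load. The main technical contribution is a lemma that reroutes the clients of a closed facility into the spare capacity of other open facilities. It takes the place of the exchange forest in earlier analyses. A logarithmic barrier handles the outliers at no loss in the ratio.

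## 1 Introduction

Facility location asks where to open service points so that opening costs and travel costs are small together. In Capacitated Facility Location (CFL), the input is a metric $d$ on a set $V$ of $n$ points, divided into clients $V_C$ and facilities $V_F$. Facility $i$ has an opening cost $f_i\ge 0$ and an integer capacity $u_i\ge 1$, and it can be opened only once. A solution opens a set $S\subseteq V_F$ and assigns every client to $S$, with at most $u_i$ clients at $i$. It pays $f(S)=\sum_{i\in S}f_i$ plus the distances from clients to their facilities.

In CFL with Outliers (CFL-O), up to $z<|V_C|$ clients may stay unassigned for free, so CFL is the case $z=0$. Let $\mathrm{conn}(S)$ be the cost of a cheapest assignment to $S$ with at most $z$ outliers. This is a minimum-cost flow value. We want to minimize $\mathrm{cost}(S)=f(S)+\mathrm{conn}(S)$.

Friggstad and Wu [14] showed that multiple-swap local search is a $(3+\epsilon)$-approximation for CFL-O when all opening costs are equal. They also identified two limits of their method: its ratio is no better than $3$ for equal costs, and no better than $5$ for unequal costs. We pass both limits by changing the function that the search minimizes.

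### 1.1 Our Results and Techniques

**Theorem 1.** *For all constants $\kappa\ge1$ and $\epsilon>0$, there is a deterministic polynomial-time $(2.375+\epsilon)$-approximation for instances of CFL-O whose nonzero opening costs differ by a factor of at most $\kappa$.*

**Theorem 2.** *For every constant $\epsilon>0$, there is a randomized polynomial-time algorithm that finds a $(3.2+\epsilon)$-approximate solution to any instance of CFL-O with high probability.*

Both theorems improve the known ratios even when $z=0$. The exponent of the running time in Theorem 1 depends on $\kappa$, and we do not obtain the ratio $2.375$ for arbitrary costs. The known hardness bound remains $1.463$ [16].

Our potential charges each client an extra price proportional to $f_i/u_i$ at its facility $i$. Suppose a fraction $\theta_i$ of the capacity of $i$ is unused. Operations that open facilities of the optimum draw clients away from $i$, and the recovered prices pay for $(1-\theta_i)f_i$. To pay for the remaining $\theta_if_i$, we test closing $i$, but count this test only with weight $\theta_i$.

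Such a test moves the clients of $i$ into spare capacity elsewhere. It opens a facility of the optimum only where spare capacity is lacking. Lemma 6 shows that these openings have total weight at most $1$ per facility. It also makes the rerouting symmetric. As a result, the rerouting cost depends only on the *optimum's* connection cost, whereas the exchange forest also pays for the local optimum's.

When costs are comparable, a relevant test opens only constantly many facilities. With arbitrary costs, it may replace one expensive facility by many cheap ones. We find such operations approximately through submodular maximization, which accounts for the gap between the two theorems.

Finally, we replace the outlier constraint by a barrier that grows logarithmically near $z$. The barrier is almost linear over the range of one test, so tests never have to be grouped to balance their outliers.

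### 1.2 Previous Work

For CFL with equal opening costs, the ratio went from $5$ [19] through $4.562$ [1], $4$ [18], and $3.732$ [11] to $3+\epsilon$ [14]. For general costs, the first constant is due to Pál, Tardos, and Wexler [23]. Improvements in [21, 25] led to the $(5+\epsilon)$-approximation of Bansal, Garg, and Gupta [6]. LP-based algorithms with larger constants appear in [4, 18]. For equal capacities the ratio $3+\epsilon$ is known [3].

Outliers were introduced by Charikar et al. [8]. For CFL-O with equal costs, [11] gave a constant and [14] improved it to $3+\epsilon$. For general costs, Dabas [10] recently obtained $60/11+\epsilon$ by merging two solutions of a penalty problem. With unequal costs, ordinary multiple-swap search has an unbounded locality gap in the presence of outliers, even without capacities [13].

Several of our ingredients are borrowed:

- The price $f_i/u_i$ is the usual linearization for soft capacities [17, 22].
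- Local search on a modified objective was used for $k$-median in [9].
- Rerouting through a facility of the optimum appears in [5], and in [3] for equal capacities.
- The path decomposition goes back to [23]. Ending paths at the outliers, and keeping the signed difference of the outlier counts, is as in [10].
- Guessing expensive facilities is from [8].
- Greedy augmentation is from [16, 22], and Luo [20] analyzed it with outliers.

## 2 The Local Search Algorithm and the Exchange Graph

Let $\epsilon>0$ be a small constant with $1/\epsilon$ an integer. All $O(\cdot)$ notation hides absolute constants. Let $S^*$ be an optimal solution, with an assignment $\sigma^*$ that leaves exactly $z$ outliers. Instances with optimum $0$ are solved by opening all free facilities, so assume the optimum is positive.

**Preprocessing.** By trying powers of two, we guess $B$ with $\mathrm{cost}(S^*)\le B\le 2\,\mathrm{cost}(S^*)$. We replace $d$ by the metric $\min\{d,10B\}$, which does not affect solutions of cost below $10B$.

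We also guess the $\epsilon^{-3}$ most expensive facilities of $S^*$. If $S^*$ has fewer, enumeration finds it. We delete all other facilities that cost more than the cheapest guessed one, and we make the guessed ones free. Now
$$f_i\le\epsilon^3B\qquad\text{for all } i\in V_F .$$
Free facilities are kept open throughout. Let $F^*$ and $C^*$ be the opening and connection costs of $S^*$ in this modified instance. For a ratio $\alpha\ge1$, it suffices to find a solution of modified cost $\alpha(F^*+C^*)+O(\epsilon B)$. We then restore the guessed costs and rescale $\epsilon$.

**The potential.** Let $R=\epsilon^2B$ and $b_t=(z+\epsilon)(1-(1-\epsilon)^t)$ for integers $t\ge0$. Define the barrier $Q$ by $Q(b_t)=tR$, with linear interpolation in between. Its slope on $[b_t,b_{t+1}]$ is
$$\lambda_t=\frac{R}{\epsilon(z+\epsilon)(1-\epsilon)^t},$$
so $Q$ is convex. We set $Q=\infty$ beyond $b_t$ for $t=3n/\epsilon^2+2$.

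There are two parameters $\beta,\omega\in(0,1]$. The *price* of facility $i$ is $c_i=\beta f_i/u_i$. During the search, an *assignment* $x$ may be fractional. It respects the capacities and leaves some total amount $k(x)$ of demand unserved. Define
$$g(x)=\sum_{i,j}x_{ij}\big(\omega\, d(i,j)+c_i\big)+Q(k(x)),\qquad \Phi(S)=f(S)+\min\{g(x): x\text{ an assignment to }S\}.$$
The value $\Phi(S)$ is computed by linear programming.

**Operations.** Starting from $S=V_F$, we apply the following operations as long as one of them decreases $\Phi$ by more than $\delta=\epsilon^3B/n$.

- **add($i$):** replace $S$ by $S+i$.
- **swap($s,A$):** for $s\in S$ with $f_s>0$ and $A\subseteq V_F-S$ with $|A|\le\epsilon^{-2}$, replace $S$ by $(S-s)\cup A$.

Section 4 extends the second operation.

The assignment $\sigma^*$ shows that $\Phi(V_F)\le 3nB$, because $Q(z)\le R(1+\epsilon^{-1}\ln(2n/\epsilon))\le nB$. We discard guesses for which this bound fails. Hence the search stops within $3n^2/\epsilon^3$ iterations.

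From now on, $S$ is the final set and $x$ is an optimal assignment for $\Phi(S)$. Write $k=k(x)$, $F=f(S)$, and $C=\sum_{i,j}x_{ij}d(i,j)$. Let $\ell_i$ be the load of $i\in S$, and let $\theta_i=1-\ell_i/u_i$.

We have $k<z+\epsilon$. By flow integrality, $S$ has enough capacity to leave only $z$ outliers. Also, the cheapest connection cost is linear in the number of allowed outliers between $z$ and $z+1$. Therefore
$$\mathrm{conn}(S)\le C/(1-\epsilon).\tag{1}$$

Choose $t$ with $k\in[b_t,b_{t+1})$, and put $\lambda^-=(1-\epsilon)\lambda_t$ and $\lambda^+=\lambda_t/(1-\epsilon)$.

**Lemma 3.** *We have $\lambda_t(z-k)\le\epsilon B$. Moreover, suppose a reassignment discards $p$ units of served demand and serves $q$ units of unserved demand, where $\lambda^+p\le R$ and $\lambda^-q\le R$. Then $Q$ changes by at most $\lambda^+p-\lambda^-q$.*

*Proof.* First, $\lambda_t(z+\epsilon-b_t)=R/\epsilon=\epsilon B$. Next, $Q(k)\le3nB$ gives $t\le 3n/\epsilon^2$, so $Q$ is finite on the following piece. That piece has slope $\lambda^+$ and length $R/\lambda^+$. The preceding piece, if there is one, has slope $\lambda^-$ and length $R/\lambda^-$. So all slopes between $k$ and $k+p-q$ lie in $[\lambda^-,\lambda^+]$. ∎

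**The Exchange Graph**

For the analysis, cut every client into equal pieces so that $x$ sends each piece to a single place. We take one piece as the unit of demand, rescale all per-unit quantities accordingly, and call the pieces clients. Thus $x$ is described by a map $\sigma$. Write $\sigma(j)=\bot^-$ if $x$ leaves $j$ unserved, and $\sigma^*(j)=\bot^+$ if $j$ is an outlier of the optimum.

The exchange graph has an arc from $\sigma(j)$ to $\sigma^*(j)$ for every client $j$. Decompose it into cycles and paths, where each path leads from a node with excess outdegree to a node with excess indegree. To *shift* a path or cycle is to move each of its clients $j$ to $\sigma^*(j)$. We may also shift only a fraction of it.

For a path or cycle $P$, let
$$d_P=\omega\sum_{j\in P}d(j,\sigma(j)),\qquad d^*_P=\omega\sum_{j\in P}d(j,\sigma^*(j)),$$
where outliers contribute $0$. Shifting a cycle, or a path from $\bot^-$ to $\bot^+$, changes neither the loads nor $k$. So $d_P\le d_P^*$ for these, by optimality of $x$. Let $\mathcal P$ be the set of all other paths.

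Put $c_{\bot^-}=\lambda^-$ and $c_{\bot^+}=\lambda^+$. The *value* and the *gain* of a path $P\in\mathcal P$ from $a$ to $b$ are
$$v_P=c_a+d_P-d^*_P,\qquad \gamma_P=v_P-c_b .$$
Within the limits of Lemma 3, shifting a collection of paths changes $g$ by at most minus their total gain.

Let $U=S-S^*$ and $T=S^*-S$. Counting degrees shows the following.

1. Exactly $\ell_s$ paths start at $s\in U$, and no path enters $s$.
2. The set $\mathcal P_o$ of paths ending at $o\in T$ has size $n_o\le u_o$.
3. The remaining paths form a set $\mathcal P_0$. They end at $\bot^+$ or in $S\cap S^*$, and at most $u_i-\ell_i$ of them end at a facility $i$.

Let $\mathcal P_{so}$ be the set of paths from $s$ to $o$, and let $n_{so}=|\mathcal P_{so}|$. For $o\in T$ and $i\in S$, define $L_{oi}=c_i+\omega\,d(o,i)$.

To *divert* a path $P\in\mathcal P_o$ to $i$ is to shift it, except that its last client goes to $i$ instead of $o$. By the triangle inequality, this changes $g$ by at most $L_{oi}-v_P$.

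**Lemma 4.**

- (a) *$\gamma_P\le0$ for all $P\in\mathcal P_0$.*
- (b) *$v_P\le L_{oi}$ for all $P\in\mathcal P_o$ and all $i\in S$ with $\theta_i>0$.*
- (c) *$L_{os}\le v_P+2d^*_P$ for all $P\in\mathcal P_{so}$.*

*Proof.* For (a), shift a small fraction of $P$. For (b), divert a small fraction of $P$ to $i$. Both are feasible, so neither decreases $g$. For (c), the triangle inequality along $P$ gives $\omega\, d(o,s)\le d_P+d_P^*$. ∎

## 3 Analysis for Comparable Opening Costs

Sections 3.1–3.3 hold for arbitrary opening costs, and Section 4 uses them again.

### 3.1 Paying for Used Capacity

For $o\in T$, let $\Lambda_o$ be $\lambda^-$ times the number of paths from $\bot^-$ to $o$. Let $\Lambda^-$ be $\lambda^-$ times the number of paths of $\mathcal P$ that start at $\bot^-$. Let $\Lambda^+$ be $\lambda^+$ times the number that end at $\bot^+$. Define the *slack* of $o$ and the total slack by
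$$\Delta_o=f_o+\delta+2\epsilon\Lambda_o-\sum_{P\in\mathcal P_o}\gamma_P,\qquad Y=\sum_{o\in T}\Delta_o-\sum_{P\in\mathcal P_0}\gamma_P .$$

**Lemma 5.** *Every $\Delta_o$ is nonnegative, and hence $Y\ge0$. Both $\Lambda^-$ and $\Lambda^+$ are $O(B)$. Finally,*
$$\beta\sum_{s\in U}(1-\theta_s)f_s+\omega C\;\le\;\beta F^*+f(T)+\omega C^*-Y+O(\epsilon B).\tag{2}$$

*Proof.* Open $o$ and shift a fraction $\min\{1,R/\Lambda_o\}$ of every path in $\mathcal P_o$. Lemma 3 applies, and add($o$) is not improving. Since $f_o+\delta\le2\epsilon R$, we get
$$\sum_{P\in\mathcal P_o}\gamma_P\le(f_o+\delta)(1+\Lambda_o/R)\le f_o+\delta+2\epsilon\Lambda_o .$$
So $\Delta_o\ge0$, and Lemma 4(a) gives $Y\ge0$.

A path from $a$ to $b$ satisfies $0\le c_a\le\gamma_P+c_b+d^*_P$. Sum this over all paths that end at a facility. Their end prices total at most $\beta F^*$, so
$$\Lambda^-\le f(T)+n\delta+2\epsilon\Lambda^-+\beta F^*+\omega C^*.$$
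Hence $\Lambda^-=O(B)$. The number of paths into $\bot^+$ equals the number out of $\bot^-$ plus $z-k$. By Lemma 3,
$$\Lambda^+\le\frac{\Lambda^-}{(1-\epsilon)^2}+\frac{\epsilon B}{1-\epsilon}=\Lambda^-+O(\epsilon B).$$

We now compute the total gain in two ways. By the definition of $Y$, it is $\sum_{P\in\mathcal P}\gamma_P=f(T)-Y+O(\epsilon B)$. On the other hand, the paths starting at $s\in U$ have total starting price $c_s\ell_s=\beta(1-\theta_s)f_s$. The cycles and paths outside $\mathcal P$ satisfy $d_P\le d_P^*$. Therefore
$$\sum_{P\in\mathcal P}\gamma_P\ge\beta\sum_{s\in U}(1-\theta_s)f_s+\Lambda^--\beta F^*-\Lambda^++\omega(C-C^*).$$
Comparing the two expressions gives (2). ∎

### 3.2 Sharing Spare Capacity

It remains to bound $\sum_{s\in U}\theta_sf_s$. The next lemma decides where the clients of a closed facility go.

**Lemma 6.** *Let $I$ be a finite set, with numbers $\theta_s\in(0,1)$ and $a_s>0$ for $s\in I$. There are a set $I'\subseteq I$ and a symmetric nonnegative matrix $M$ with zero diagonal and row sums $M_s$ such that:*

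- (a) $\sum_{s\in I'}\theta_s\le1$;
- (b) *$M_s\le\theta_sa_s$ for all $s$, with equality for $s\notin I'$;*
- (c) *$M_{ss'}/\theta_s\le a_{s'}\theta_{s'}/(1-\theta_{s'})$ for all $s,s'$.*

*Proof.* If $\sum_s\theta_s\le1$, take $I'=I$ and $M=0$. Otherwise, maximize
$$\sum_{s\in I}\theta_sa_s\ln\frac{p_s}{1-p_s}\qquad\text{subject to}\qquad 0<p_s\le\theta_s,\quad\sum_{s\in I}p_s=1 .$$
Each term is bounded above and tends to $-\infty$ as $p_s\to0$, so a maximizer $p$ exists.

The partial derivatives at $p$ are $h_s=\theta_sa_s/(p_s(1-p_s))$. Let $\Pi=\min_sh_s$. If $p_s<\theta_s$, we can move a little mass to $s$ from any other coordinate, so optimality forces $h_s=\Pi$.

Set $I'=\{s:p_s=\theta_s\}$ and $M_{ss'}=\Pi p_sp_{s'}$ for $s\ne s'$. Property (a) follows from $\sum_s p_s=1$. Property (b) follows from $M_s=\Pi p_s(1-p_s)=\theta_sa_s\Pi/h_s$. For (c),
$$\frac{M_{ss'}}{\theta_s}\le\Pi p_{s'}\le\frac{\theta_{s'}a_{s'}}{1-p_{s'}}\le\frac{\theta_{s'}a_{s'}}{1-\theta_{s'}}.\qquad∎$$

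For each $o\in T$, apply the lemma to $I_o=\{s\in U:\theta_s>0,\ n_{so}>0\}$ with $a_s=n_{so}$. This gives $I'_o$ and $M^o$. Say that $s$ *needs* $o$ if $s\in I'_o$, and let $N_s$ be the set of facilities that $s$ needs. By (a),
$$\sum_{s:\,o\in N_s}\theta_s\le1\qquad\text{for every }o\in T.\tag{3}$$

For $s\in I_o$, the *detour of $s$ at $o$* diverts a fraction $M^o_{ss'}/(\theta_sn_{so})$ of every path in $\mathcal P_{so}$ to $s'$, for each $s'\in I_o-s$. In total it diverts the fraction $\varphi_{so}=M^o_s/(\theta_sn_{so})\le1$ of each path. By (b), $\varphi_{so}=1$ unless $s$ needs $o$.

All detours of $s$ can be performed together. By (c), they send at most
$$\sum_o \frac{n_{s'o}\,\theta_{s'}}{1-\theta_{s'}}\le\frac{\ell_{s'}\theta_{s'}}{1-\theta_{s'}}=\theta_{s'}u_{s'}$$
units to $s'$, which is its spare capacity.

Let $\bar v_{so}$ be the average value of a path in $\mathcal P_{so}$. The detour changes $g$ by at most
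$$E_{so}=\sum_{s'}\frac{M^o_{ss'}}{\theta_s}\,(L_{os'}-\bar v_{so}),$$
which is nonnegative by Lemma 4(b). The symmetry of $M^o$ and Lemma 4(c) give
$$\sum_{s\in I_o}\theta_sE_{so}=\sum_{s\in I_o}M^o_s\,(L_{os}-\bar v_{so})\le2\sum_{s\in I_o}\theta_s\varphi_{so}\sum_{P\in\mathcal P_{so}}d^*_P .\tag{4}$$
Note that the connection cost of $x$ does not appear on the right. We put $E_{so}=0$ for $s\notin I_o$.

### 3.3 The Test Swaps

For $s\in U$, let $w_s$ be $\sum_{o\in N_s}(f_o+\Lambda_o)$ plus $\lambda^+$ times the number of paths from $s$ to $\bot^+$. By (3) and Lemma 5,
$$\sum_{s\in U}\theta_sw_s\le F^*+\Lambda^-+\Lambda^+=O(B).$$
Call $s\in U$ *testable* if $\theta_s>0$, $f_s>0$, and $w_s\le f_s/\epsilon$. Every other $s\in U$ has $\theta_sf_s\le\epsilon\theta_sw_s$, so
$$\sum_{s\in U\text{ not testable}}\theta_sf_s=O(\epsilon B).\tag{5}$$

For testable $s$, split $N_s$ into $A_s=\{o\in N_s:f_o>\epsilon f_s\}$ and $W_s=N_s-A_s$. Since $w_s\le f_s/\epsilon$, we have $|A_s|\le\epsilon^{-2}$. Obtain an assignment $x^s$ from $x$ as follows.

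- Open $A_s$ and shift every path that ends in $A_s$, wherever it starts.
- Shift every path of $\mathcal P_0$ that starts at $s$.
- Perform the detour of $s$ at every $o\notin A_s$ with $s\in I_o$.

Let $K_s=\sum_{o\in A_s}\Delta_o+\sum_{o\notin A_s}E_{so}-\sum_{P\in\mathcal P_0\text{ starting at }s}\gamma_P$.

**Lemma 7.** *The assignment $x^s$ is feasible for $S\cup A_s$. Its load at $s$ is $\sum_{o\in W_s}(1-\varphi_{so})n_{so}$, and*
$$f(A_s)+g(x^s)\le g(x)+K_s .$$

*Proof.* The paths used are client-disjoint. The three steps add load to $A_s$, to $S\cap S^*$, and to $U-s$, respectively. These sets are disjoint. Properties 2 and 3 and the bound in Section 3.2 show that the added load fits.

By Property 1, each client of $s$ starts a path. The only ones left behind are the undiverted fractions of the paths to $W_s$.

Lemma 3 applies because $w_s\le f_s/\epsilon\le R$. The cost bound then follows from $f_o-\sum_{P\in\mathcal P_o}\gamma_P\le\Delta_o$. ∎

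### 3.4 Proof of Theorem 1

Take $\beta=1$, $\omega=11/16$, and $\epsilon<1/\kappa$. Every closed facility has positive cost, so all sets $W_s$ are empty. Thus $x^s$ leaves $s$ unused. Since swap($s,A_s$) is not improving, Lemma 7 gives $f_s\le K_s+\delta$ for each testable $s$.

Multiply by $\theta_s$ and sum. By (3), each $\Delta_o$ receives total weight at most $1$. With (4) and (5) we get
$$\sum_{s\in U}\theta_sf_s\le Y+2\omega C^*+O(\epsilon B).$$
Add (2), add $f(S\cap S^*)$ to both sides, and use $f(S\cap S^*)+f(T)=F^*$. The result is
$$F+\omega C\le2F^*+3\omega C^*+O(\epsilon B).\tag{6}$$

We finish with greedy augmentation. Repeatedly open the facility with the largest decrease in $\mathrm{conn}$ per unit of opening cost, and return the cheapest solution seen.

The function $\mathrm{conn}$ is supermodular on supersets of $S$, by Lemma 10 in Appendix A. So while the gap $\mathrm{conn}-C^*$ is positive, the individual decreases offered by the closed facilities of $S^*$ sum to at least this gap. Opening the chosen facility $i$ therefore multiplies the gap by at most $1-f_i/F^*$.

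Consider the first moment at which the gap is nonpositive or the amount spent reaches $F^*\ln(1/\omega)$. The amount spent is then at most $F^*\ln(1/\omega)+\epsilon^3B$. The connection cost is at most $\omega\,\mathrm{conn}(S)+(1-\omega)C^*$. By (1) and (6), this solution costs at most
$$\big(2+\ln(1/\omega)\big)F^*+(1+2\omega)\,C^*+O(\epsilon B).$$
For $\omega=11/16$, both coefficients are at most $2.375$. ∎

## 4 Arbitrary Opening Costs

Now take $\omega=1$ and $\beta=5/6$. The sets $W_s$ may be large, so a swap must be able to open many cheap facilities.

Fix $s$ and $A$. Let $S'=(S-s)\cup A$, and let $W$ be the set of facilities outside $S\cup A$ that cost at most $\epsilon f_s$. A *plan* consists of:

- a set $N\subseteq W$;
- an assignment $x^1$ to $S'\cup N$, whose loads on $N$ we denote by $h_o$;
- an assignment $x^0$ to $S'+s$ whose load at $s$ is $m=\sum_{o\in N}h_o$.

In $x^1$, clients go directly to $N$. In $x^0$, we think of them as travelling to $N$ by way of $s$. The *value* of the plan is
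$$f(S')+f(N)+\Big(1-\frac1e\Big)g(x^1)+\frac1e\Big(g(x^0)-c_sm+\sum_{o\in N}h_o\big(c_o+d(s,o)\big)\Big).$$

**Lemma 8.** *A randomized polynomial-time algorithm finds $X\subseteq W$ such that, with high probability, $\Phi(S'\cup X)$ is at most the value of every plan plus $\epsilon f_s+\delta$.*

The proof is in Appendix A. In this section, swap($s,A$) computes $X$ and proposes $S'\cup X$. By a union bound, we may assume that all calls succeed.

The next lemma bounds the cost of sending one client to a cheap facility under a plan.

**Lemma 9.** *If $s\in I_o$ and $P\in\mathcal P_{so}$, then*
$$c_o-v_P+\frac2e\,d_P\le\frac{\Delta_o}{n_o}+2d^*_P+\frac{d_P}{5}.$$

*Proof.* Let $\bar v$ be the average value of a path in $\mathcal P_o$. Parts (b) and (c) of Lemma 4 give $\bar v\le L_{os}\le v_P+2d^*_P$.

By the definition of $\Delta_o$, and since $f_o=\frac65u_oc_o\ge\frac65n_oc_o$,
$$n_o\bar v\ge f_o-\Delta_o+n_oc_o\ge\tfrac{11}{5}n_oc_o-\Delta_o .$$
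Hence $c_o\le\frac5{11}v_P+\frac{10}{11}d^*_P+\Delta_o/n_o$.

Also, $2/e<\frac15+\frac6{11}$ and $d_P\le v_P+d^*_P$. So $\frac2ed_P\le\frac15d_P+\frac6{11}v_P+\frac6{11}d^*_P$. Adding the last two bounds proves the lemma. ∎

**Proof of Theorem 2.** Let $s$ be testable. We build a plan for swap($s,A_s$) with $N=W_s$ and $x^0=x^s$. To obtain $x^1$ from $x^s$, shift the remaining fraction $1-\varphi_{so}$ of each path $P\in\mathcal P_{so}$, for every $o\in W_s$. By Lemma 7, this empties $s$.

Relative to $g(x^s)$, one unit of such a path $P$ adds $c_o-v_P$ to $g(x^1)$. In the last parenthesis of the plan's value, it adds
$$c_o-c_s+d(s,o)\le c_o-c_s+d_P+d_P^*=c_o-v_P+2d_P .$$
The swap is not improving, so Lemmas 7 and 8 give
$$(1-\epsilon)f_s\le2\delta+K_s+\sum_{o\in W_s}\Big(f_o+(1-\varphi_{so})\sum_{P\in\mathcal P_{so}}\big(c_o-v_P+\tfrac2e d_P\big)\Big).$$

Apply Lemma 9, multiply by $\theta_s$, and sum over all testable $s$. The terms on the right add up as follows.

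- Each $o\in N_s$ contributes at most $\Delta_o$ to the inequality for $s$. By (3), these terms and the gains of $\mathcal P_0$ total at most $Y$.
- The terms $f_o$ total at most $f(T)$, again by (3).
- For $P\in\mathcal P_{so}$, the term $d^*_P$ has coefficient at most $2\theta_s\varphi_{so}$ from (4), and at most $2\theta_s(1-\varphi_{so})$ from Lemma 9. These terms total at most $2C^*$.
- The terms $d_P/5$ total at most $C/5$.

Together with (5), this yields
$$(1-\epsilon)\sum_{s\in U}\theta_sf_s\le Y+f(T)+2C^*+\tfrac15C+O(\epsilon B).$$
Dividing (2) by $\beta$ gives
$$\sum_{s\in U}(1-\theta_s)f_s+\tfrac65C\le F^*+\tfrac65f(T)+\tfrac65C^*-\tfrac65Y+O(\epsilon B).$$
We add these two inequalities, include $f(S\cap S^*)$, and use $Y\ge0$:
$$(1-\epsilon)F+C\le F^*+f(S\cap S^*)+\tfrac{11}5f(T)+\tfrac{16}5C^*+O(\epsilon B)\le3.2\,(F^*+C^*)+O(\epsilon B).$$
Theorem 2 now follows from (1). ∎

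## 5 Tight Examples for Local Search

Neither coefficient in (6) can be lowered for local optima of our potential. The examples have $\beta=1$ and a common opening cost $f$. They have no outliers, so we omit the barrier and the guessing step. Distances are shortest-path distances, and $r$ is large.

For the coefficient of $F^*$, take $r$ clients, each co-located with its own facility of capacity $1$. A further facility $s$ has huge capacity and lies at distance $2f/\omega$ from every client. Consider $S=\{s\}$. An add operation pays $f$ for opening and $f$ in prices, and it saves only $2f$ plus the negligible price $c_s$. No swap can close $s$, since it opens too few facilities. Here $F+\omega C=(2r+1)f$, while $F^*=rf$ and $C^*=0$.

For the coefficient of $C^*$, place $r$ clients at distance $1$ from a facility $o$. Give each client a private facility at distance $1$ from it. All capacities are $r$, and $f=2\omega$. Let $S$ consist of the private facilities. Closing one of them saves $f$ but sends its client to distance $3$, which costs $2\omega$. Swapping it for $o$ changes nothing, and adding $o$ only adds cost. Here $F+\omega C=3\omega r$, while $F^*=2\omega$ and $C^*=r$.

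We do not claim that the ratio $3.2$ is tight for the algorithm of Section 4.

## Appendix A: Finding the Cheap Facilities in a Swap

We use the classical fact that parallel arcs are substitutes [15], in the following form.

**Lemma 10.** *Consider a minimum-cost flow problem with convex arc costs and some optional nodes. Each optional node has no supply and exactly one outgoing arc, and all these arcs lead to the same node $\tau$. Let $\Gamma(X)$ be the optimum when only the optional nodes in $X$ may be used. If $\Gamma(\emptyset)$ is finite, then $\Gamma$ is nonincreasing and supermodular.*

*Proof.* Monotonicity is clear. Let $X\subseteq X'$ and $a\notin X'$. Take optimal flows $\psi$ for $X$ and $\psi'$ for $X'+a$. Decompose $\psi'-\psi$ into simple cycles that agree with it in sign on every arc.

A cycle through an optional node outside $X$ must continue from that node to $\tau$. Hence it contains at most one such node. Let $\zeta$ be the sum of the cycles through $a$. Then $\psi+\zeta$ is feasible for $X+a$, and $\psi'-\zeta$ is feasible for $X'$. Convexity on each arc gives $\Gamma(X+a)+\Gamma(X')\le\Gamma(X)+\Gamma(X'+a)$. ∎

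For $\mathrm{conn}$, the optional nodes are the facilities outside $S$, and $\tau$ is the sink.

We also use a result of Feldman [12, Theorem 1], which builds on Sviridenko, Vondrák, and Ward [24]. Let $G$ be a monotone submodular function with $G(\emptyset)=0$ and multilinear extension $\hat G$. Let $w$ be a weight vector, and let $\mathcal Q$ be a polytope in the unit cube over which linear functions can be optimized efficiently. In time polynomial in the size of the ground set and $1/\epsilon'$, one finds $y\in\mathcal Q$ such that, with high probability,
$$\hat G(y)-w\cdot y\ge(1-1/e)\,G(Z)-w(Z)-O(\epsilon')\max_aG(\{a\})$$
for every set $Z$ whose indicator vector lies in $\mathcal Q$. The theorem is stated there for an optimal $Z$, but its proof uses only that $Z$ is feasible.

**Proof of Lemma 8.** Fix a plan of least finite value. Let $\pi_o=c_o+d(s,o)\le11B$ and $\eta=1/\lceil100nB/\delta\rceil$. Drop the facilities with $h_o=0$ from $N$, and round each remaining $h_o$ up to a multiple $h'_o$ of $\eta$. This increases $\sum_o h_o\pi_o$ by at most $\delta/9$. We guess $m'=\sum_oh'_o$ among the polynomially many multiples of $\eta$ up to $2n$.

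*The set function.* An *element* is a pair $(o,h)$, where $o\in W$ and $h\le\min\{u_o,n\}$ is a positive multiple of $\eta$. It represents a copy of $o$ with capacity $h$, and its weight is $f_o+h\pi_o$.

For a set $X$ of elements, let $\Gamma(X)$ be the least cost of an assignment to $S'$, $s$, and $X$, under these rules:

- Demand sent to $S'$ or left unserved is charged as in $g$.
- A unit of client $j$ costs $d(j,s)$ at $s$, and $d(j,o)-d(s,o)$ at a copy of $o$.
- The total load on $s$ and $X$ is at most $m'$.

We model the last rule by routing $s$ and all elements through one node $\tau$ of capacity $m'$. By Lemma 10, $\Gamma$ is nonincreasing and supermodular.

Let $Z=\{(o,h'_o):o\in N\}$. The two assignments of the plan show that
$$\Gamma(\emptyset)\le g(x^0)-c_sm,\qquad\Gamma(Z)\le g(x^1)-\sum_{o\in N}h_o\pi_o .$$
Apply the cited result to $G=\Gamma(\emptyset)-\Gamma$ and the polytope
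$$\mathcal Q=\Big\{y\ge0:\ \sum_hy_{o,h}\le1\text{ for all }o,\quad\sum_{o,h}h\,y_{o,h}=m'\Big\}.$$
All values of $G$ are at most $\mathrm{poly}(n)\cdot B$, so an inverse-polynomial $\epsilon'$ suffices. We obtain $y\in\mathcal Q$ with
$$f(S')+\hat\Gamma(y)+w\cdot y\le(\text{value of the plan})+\delta/2,\tag{7}$$
where $\hat\Gamma$ is the multilinear extension of $\Gamma$.

*One copy per facility.* Put $y_o=\sum_hy_{o,h}$ and, when $y_o>0$, put $\bar h_o=\sum_hh\,y_{o,h}/y_o\le u_o$. Replace all copies of $o$ by the single copy $(o,\bar h_o)$, taken with probability $y_o$. This preserves $w\cdot y$ and the total expected capacity $m'$.

It also does not increase $\hat\Gamma$. Indeed, $\Gamma$ is a convex function of the total capacity at $o$. Under independent sampling, this capacity has mean $y_o\bar h_o$, and it is zero with probability at least $1-y_o$. Set aside an event of probability exactly $1-y_o$ on which it is zero, and apply Jensen's inequality on the complement. We do this for one facility at a time. Lemma 10 still applies to the new copies.

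*Rounding.* We use pipage rounding [2, 7]. While two coordinates $y_o$ and $y_{o'}$ are fractional, move along the line with direction $(1/\bar h_o,-1/\bar h_{o'})$ until one of them becomes integral. Choose the sign at random so that the expected displacement is zero.

By supermodularity, $\hat\Gamma$ is concave on this line. Hence the expectation of the left side of (7) does not increase. The equation $\sum_o y_o\bar h_o=m'$ is preserved. At the end, at most one coordinate is fractional. Let $X$ be the support of $y$.

Average the optimal flows with and without the fractional element, using the weights given by $y$. This gives a flow of cost at most $\hat\Gamma(y)$ whose load at each $o\in X$ is at most $y_o\bar h_o$. The total load on $s$ and $X$ is at most $m'=\sum_o y_o\bar h_o$. So the demand at $s$ can be forwarded to $X$ without exceeding these bounds.

Each unit that ends at $o$, whether directly or by forwarding, costs at most $\pi_o$ more in $g$ than it did in $\Gamma$. Opening the fractional facility in full costs at most $\epsilon f_s$ extra. Therefore
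$$\Phi(S'\cup X)\le f(S')+\hat\Gamma(y)+w\cdot y+\epsilon f_s .$$

By (7), the expectation of $\Phi(S'\cup X)$ is at most the value of the plan plus $\epsilon f_s+\delta/2$. This bound is at most $\mathrm{poly}(n)\cdot B$, and $\Phi$ is nonnegative. By Markov's inequality, one rounding is within a further $\delta/2$ of the bound with inverse-polynomial probability. We repeat the procedure polynomially many times for every guess $m'$ and return the best set found. ∎
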